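\documentclass[10pt,twoside]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sn}{\mathfrak S}
\newcommand{\An}{\mathfrak A}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\db}{\bar d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\psd}{\succeq 0}

\title{The Permanental-Dominance Conjecture in Order Five\\
and for Primitive Groups of Large Degree}
\author{Claude}
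\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The subgroup form of Lieb's permanental-dominance conjecture has been verified
through order four, and its immanant specialization through order fifteen.
This paper proves the conjecture for every subgroup of $\Sn_5$ and for every
primitive permutation group of sufficiently large degree.  In particular, the
permanent dominates the normalized immanant of $\lambda$ on the Hermitian
positive-semidefinite cone for all but finitely many partitions $\lambda$.  In
every order, dominance is also proved for the partitions with $\ell$ rows and
$\lambda_1\geq20(\ell-2)$.  The large-order argument combines two inequalities
that remove rows and columns from a Young diagram with a dominance theorem for
class functions that decay geometrically in the number of moved points.
\end{abstract}

\noindent\textbf{Key words.} permanent, generalized matrix function, immanant,
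positive-semidefinite matrix, character theory, primitive group

\smallskip
\noindent\textbf{AMS subject classifications.} 15A15, 15B57, 20C30, 20B15

\section{Introduction and main theorem}\label{sec:introduction}

The permanental-dominance conjecture predicts that no normalized generalized
matrix function exceeds the permanent on a Hermitian positive-semidefinite
matrix.  Zeng recently proved it for all subgroups of $\Sn_4$ \cite{zeng}.  The
main result below settles order five.  It also settles all sufficiently large
orders for the full symmetric group, and indeed for every primitive group.

Schur showed that the determinant is the smallest normalized generalized matrix
function on the positive-semidefinite cone \cite{schur}.  Lieb proved a block
inequality for the permanent and conjectured that the permanent is the largest
\cite{lieb}.  The stronger permanent-on-top conjecture is false already in
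order five, so it cannot supply a proof there.  Wanless \cite{wanless} surveys
these developments.  Before Zeng's theorem, the statement for arbitrary
subgroups was available only through order three; see \cite{tabata}.

More is known for immanants, the case $H=\Sn_n$.  Heyfron ordered the hook
immanants \cite{heyfron}.  Pate developed row-appending and partial-swap
inequalities, which cover several infinite families and all orders up to
thirteen \cite{pate1997,pate1998,pate1999}.  His families include the
rectangles with a fixed number of sufficiently long rows.  Li reached order
fifteen by exact certificates and obtained further families, among them
partitions with a dominant first row \cite{li}.  To our knowledge, no order
above fifteen had been settled for all partitions.

For $H\leq\Sn_n$, a character $\chi$ of $H$, and $A\in M_n(\CC)$, put
\[
 a_\sigma:=\prod_{i=1}^nA_{i,\sigma(i)},\qquad
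 d_\chi^H(A):=\sum_{\sigma\in H}\chi(\sigma)a_\sigma .
\]
A partition $\lambda\vdash n$ has $\ell(\lambda)$ rows and labels a character
$\chi_\lambda$ of $\Sn_n$ of degree $f^\lambda$.  Its normalized immanant is
$\db_\lambda:=d_{\chi_\lambda}^{\Sn_n}/f^\lambda$.

\begin{theorem}[Permanental dominance]\label{thm:main}
There is an absolute constant $n_0$ with the following property.  Let
$H\leq\Sn_n$, let $\chi$ be an irreducible complex character of $H$, and let
$A\in M_n(\CC)$ satisfy $A\psd$.  Then
\begin{equation}\label{eq:main}
 \frac{d_\chi^H(A)}{\chi(1)}\leq\per A
\end{equation}
in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $n\leq5$ and $H$ is arbitrary;
\item $n\geq n_0$ and $H$ is primitive, for example $H=\Sn_n$ or $H=\An_n$;
\item $n$ is arbitrary, $H=\Sn_n$, and $\chi=\chi_\lambda$ with
$\lambda_1\geq20(\ell(\lambda)-2)$.
\end{enumerate}
\end{theorem}

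Thus the immanant conjecture can fail for at most finitely many partitions.
Theorem~\ref{thm:main} falls short of the full conjecture in two respects.  We
have not computed $n_0$, and our argument would give a very large value.  We
also do not treat intransitive or imprimitive groups beyond order five.  Adding
fixed points embeds every permutation group in all larger degrees, so (b)
without a hypothesis on $H$ would be equivalent to the full conjecture.

The proof has an algebraic part and an analytic part.  The algebraic part
handles wide diagrams exactly.  It also shows that a long row or column can be
cut from any diagram at the price of a small positive-semidefinite perturbation
of the matrix.  The analytic part shows that the permanent dominates every
class function with sufficiently fast geometric decay, which includes the
normalized characters of diagrams having no long row or column.

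The two parts are joined by the quantity
\[
 \Delta(A)=\tr\,(A^{1/2}-I)^2 .
\]
For a matrix with unit diagonal, cutting off all long rows and columns costs a
factor $e^{\delta\Delta(A)}$ with $\delta$ arbitrarily small.  A diagram that
is not wide and needs cutting has a first column of length proportional to $n$.
Deleting that many random indices from the permanent gains a factor
$e^{-c\Delta(A)}$, which pays for the cuts.

Several ingredients come from earlier work.  The positivity of partial swaps
used in Lemma~\ref{lem:alternating} is due to Pate \cite{pate1997}, and the
content expansion in that lemma appears in Li's paper \cite{li}.  Lower bounds
for permanents by Gaussian integrals and a diagonal majorant go back to Anari,
Gurvits, Oveis Gharan, and Saberi \cite{agos}.  A change of Gaussian
covariance like the one in Proposition~\ref{prop:decay} is used in Zhang's
solution of Chollet's conjecture \cite{zhang}.  Part (a) builds on Zeng's
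theorem and follows his use of cycle sums and moments.

Section~\ref{sec:reductions} fixes notation and records the properties of
$\Delta$.  Section~\ref{sec:five} treats order five.  Section~\ref{sec:cuts}
proves the row and column inequalities, and Section~\ref{sec:analytic} proves
the analytic estimates.  Section~\ref{sec:large} combines them and completes
Theorem~\ref{thm:main}.  Section~\ref{sec:rank} gives a consequence for matrices
of low rank.

\section{Reductions and notation}\label{sec:reductions}

\subsection{Correlation matrices and Lieb's inequality}

If $A\psd$ has a zero diagonal entry, both sides of~\eqref{eq:main} vanish.
Otherwise a positive diagonal congruence multiplies both sides by the same
factor and makes the diagonal equal to one.  From now on $A$ is a
\emph{correlation matrix}, that is, $A\psd$ with unit diagonal, and
\[
 X:=A-I,\qquad x_e:=|A_{ij}|^2\in[0,1]\quad\text{for an edge }e=\{i,j\}.
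\]
We write $M_S$ for a principal submatrix, $\norm{\cdot}$ for the operator norm,
and $\norm{\cdot}_F$ for the Frobenius norm.  The number of points moved by
$\sigma$ is $s(\sigma)$.  For any function $\phi$ on $\Sn_n$ we put
$d_\phi(A)=\sum_\sigma\phi(\sigma)a_\sigma$.  Generalized matrix functions are
nonnegative on positive-semidefinite matrices, and those of the empty matrix
equal one.

Lieb's theorem \cite{lieb} states that, for every index set $S$ and every $r$,
\begin{equation}\label{eq:lieb-terms}
 \sum_{\sigma:\,|\sigma(S)\setminus S|=r}a_\sigma\geq0 .
\end{equation}
In particular,
\begin{equation}\label{eq:lieb}
 \per A\geq\per A_S\,\per A_{S^c},\qquad 1\leq\per A_S\leq\per A .
\end{equation}

\subsection{Distance from an orthonormal system}

For $M\psd$ let $\Delta(M)=\norm{M^{1/2}-I}_F^2$.  By the polar decomposition,
\begin{equation}\label{eq:procrustes}
 \Delta(M)=\min\sum_i\norm{v_i-e_i}^2,
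\end{equation}
where $(v_i)$ has Gram matrix $M$ and $(e_i)$ is orthonormal in the same Hilbert
space.  For an index set $S$, let $P$ be the orthogonal projection onto the span
of the $v_i$ with $i\in S$.  We denote by $B(M,S)$ the Gram matrix of the
vectors $Pv_j$ with $j\notin S$.

\begin{lemma}[Properties of $\Delta$]\label{lem:delta}
Let $M,E\psd$, and let $A$ be an $n\times n$ correlation matrix.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Delta(M_S)\leq\Delta(M)$ and $\Delta(M+E)\leq\Delta(M)+\tr E$.
\item $0\preceq B(M,S)\preceq M_{S^c}$ and $\tr B(M,S)\leq2\Delta(M)$.
\item $\Delta(A)\leq2|U|+\norm{X_{U^c}}_F^2$ for every index set $U$.
\item $\norm X_F^2\leq4n\Delta(A)$ and
$\norm X_F\leq2\sqrt{\Delta(A)}+\Delta(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use~\eqref{eq:procrustes}: either discard indices, or add Gram vectors
of $E$ in new orthogonal directions.  The matrix inequalities in (ii) are
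immediate.  Since $P$ has rank at most $|S|$, an optimal system
in~\eqref{eq:procrustes} satisfies
\[
 \sum_{j\notin S}\norm{Pe_j}^2\leq\sum_{i\in S}\bigl(1-\norm{Pe_i}^2\bigr)
 \leq\sum_{i\in S}\norm{v_i-e_i}^2 .
\]
Together with $\norm{Pv_j}^2\leq2\norm{v_j-e_j}^2+2\norm{Pe_j}^2$, this proves
(ii).  For (iii), note that $\Delta(A_{U^c})\leq\norm{X_{U^c}}_F^2$, and take
the $e_i$ with $i\in U$ in new orthogonal directions.  Finally, (iv) follows
from $X=(A^{1/2}+I)(A^{1/2}-I)=(A^{1/2}-I)^2+2(A^{1/2}-I)$ and $\norm A\leq n$.
\end{proof}

\section{A general inequality and the order-five cases}\label{sec:five}

\subsection{Six cycle aggregates}

In this section only, $n=5$, and $T,D,C,E,F,G$ denote the sums of $a_\sigma$
over the permutations whose nontrivial cycles have lengths
$(2)$, $(2,2)$, $(3)$, $(3,2)$, $(4)$, $(5)$, respectively.  Thus
\[
 \per A=1+T+D+C+E+F+G,
\]
where $T=\sum_ex_e$ and $D$ is the sum of $x_ex_f$ over the fifteen pairs of
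disjoint edges.

\begin{lemma}[Lower bound in order five]\label{lem:five}
Every $5\times5$ correlation matrix satisfies
\[
 \per A\geq1+\tfrac65D+\tfrac1{50}T^2 .
\]
\end{lemma}

\begin{proof}
Summing~\eqref{eq:lieb-terms} with $r=2$ over the ten sets $S$ of size two gives
$4D+6E+2F+5G\geq0$.  The two three-cycles on a triangle $\{e,f,g\}$ contribute at
most $2\sqrt{x_ex_fx_g}\leq\frac23(x_e+x_f+x_g)$.  Multiplying by the weight of
the complementary edge and summing gives $E\leq\frac43D$.  Therefore
\begin{equation}\label{eq:five-first}
 \per A\geq1+T+C-\tfrac1{15}D+\tfrac35F .
\end{equation}
Counting closed walks gives $\tr X^2=2T$, $\tr X^3=3C$, and
\[
 \tr X^4=2T^2-4D+4F,\qquad
 \sum_i\bigl((X^2)_{ii}\bigr)^2=T^2-2D+\sum_ex_e^2\leq T^2-2D+T .
\]
By Cauchy--Schwarz, $4T^2=(\tr AX)^2=(\tr X^2)^2$ is at most five times each of
$\tr AX^2$, $\tr X^4$, and $\sum_i((X^2)_{ii})^2$.  These three bounds read
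\[
 C\geq\tfrac4{15}T^2-\tfrac23T,\qquad F\geq D-\tfrac3{10}T^2,\qquad
 T\geq2D-\tfrac15T^2 .
\]
The first two turn~\eqref{eq:five-first} into
$\per A\geq1+\frac13T+\frac8{15}D+\frac{13}{150}T^2$, and the third finishes the
proof.
\end{proof}

\subsection{Subgroups and characters}

We use two known cases of~\eqref{eq:main}: all subgroups of $\Sn_4$
\cite{zeng}, and all irreducible characters of $\Sn_5$ \cite{pate1998}.

\begin{proposition}[Order five]\label{prop:five}
Inequality~\eqref{eq:main} holds for every subgroup of $\Sn_5$.
\end{proposition}

\begin{proof}
If $H$ fixes a point, apply the order-four theorem and~\eqref{eq:lieb}.  Any
other intransitive group lies, after relabeling, in $\Sn_3\times\Sn_2$.  Let $K$
be its projection to $\Sn_3$, and put $A'=A_{\{1,2,3\}}$ and $x=|A_{45}|^2$.
Either $H=K\times\Sn_2$, or $H$ is the graph of a homomorphism
$\varepsilon:K\to\Sn_2\cong\{\pm1\}$.  Accordingly, for an irreducible character
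$\psi$ of $K$ with $\psi(1)=\chi(1)$, the value $d_\chi^H(A)$ equals
\[
 (1\pm x)\,d_\psi^K(A')\qquad\text{or}\qquad
 \tfrac{1+x}2\,d_\psi^K(A')+\tfrac{1-x}2\,d_{\psi\varepsilon}^K(A').
\]
The order-three case and~\eqref{eq:lieb} bound both by $\chi(1)\per A$.

A transitive group is $\Sn_5$, $\An_5$, or conjugate to a subgroup of the affine
group $F_{20}$ of $\mathbb Z/5$.  Suppose that $\sigma$ is a five-cycle, and let
$g$ be the geometric mean of $x_e$ over its pentagon.  By AM--GM,
\begin{equation}\label{eq:pentagon}
 |a_\sigma|=g^{5/2}\leq g^2\leq\tfrac15\sum x_ex_f,
\end{equation}
where the sum runs over the five pairs of disjoint edges of the pentagon.
Hence the sum of $|a_\sigma|$ over all five-cycles is at most $\frac85D$.

The characters of $\An_5$ of degrees one, four, and five are restrictions from
$\Sn_5$, so their normalized functions are averages of two normalized
immanants.  A normalized character of degree three is negative on double
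transpositions, vanishes on three-cycles, and has modulus at most
$(1+\sqrt5)/6<3/4$ on five-cycles.  Its function is at most $1+\frac65D$, and
Lemma~\ref{lem:five} applies.

For $H\leq F_{20}$ it suffices to prove $\sum_{\sigma\in F_{20}}|a_\sigma|\leq\per A$.
The edges of difference $\pm1$ and $\pm2$ form two pentagons.  Let $g_1,g_2$ be
their geometric means, numbered so that $g_1\geq g_2$.  Write
$D=D_0+D_1+D_2$, where $D_j$ collects the pairs inside pentagon $j$ and $D_0$
collects the five mixed pairs.  The mixed pairs use each edge once, so AM--GM
gives
\[
 D_0\geq5g_1g_2,\qquad D_1\geq5g_1^2,\qquad T\geq5(g_1+g_2).
\]
The five involutions of $F_{20}$ contribute $D_0$.  Each of the two four-cycles
fixing a given point contributes the geometric mean of the terms of $D_1$ and
$D_2$ that omit this point.  Thus the four-cycles contribute at most
$2\sqrt{D_1D_2}\leq\frac56D_1+\frac65D_2$.  The four nontrivial translations
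contribute at most $2g_1^2+2g_2^2$.  Lemma~\ref{lem:five} now gives
\[
 \per A-\sum_{\sigma\in F_{20}}|a_\sigma|
 \geq\tfrac15D_0+\tfrac{11}{30}D_1+\tfrac1{50}T^2-2g_1^2-2g_2^2
 \geq\tfrac13g_1^2+2g_1g_2-\tfrac32g_2^2\geq0 .\qedhere
\]
\end{proof}

\section{Removing rows and columns}\label{sec:cuts}

We use standard facts on $\Sn_n$: the branching, Pieri, and hook rules,
Schur--Weyl duality \cite{jk}, and the spectrum of the Jucys--Murphy elements
\cite{ov}.  Let $\mathcal S^\lambda$ be the irreducible module, $P_\lambda$ the
central idempotent, and $h_\lambda=n!/f^\lambda$ the product of the hook
lengths.  The content of the box $b=(i,j)$ is $c(b)=j-i$.

Let $v_1,\dots,v_n\in\mathcal V$ be Gram vectors of $M\psd$, and put
$v=v_1\otimes\dots\otimes v_n$.  The group $\Sn_n$ permutes the tensor factors.
If $\EE$ denotes the average over all orderings of the $v_i$, Schur's lemma gives
\begin{equation}\label{eq:average}
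 \EE\ip v{gv}=\sum_{\kappa\vdash n}\frac{f^\kappa}{n!}\chi_\kappa(g)\db_\kappa(M)
 \qquad(g\in\CC[\Sn_n]).
\end{equation}

\subsection{Wide diagrams}

\begin{lemma}[Alternating expansion]\label{lem:alternating}
Let $\lambda$ have first row $p$ and $k+2\geq2$ rows, and let $M\psd$.  There
are numbers $m_0,\dots,m_p\geq0$ such that
\begin{equation}\label{eq:alternating}
 \db_\lambda(M)=\sum_{r=0}^p(-1)^rm_r,\qquad (r+1)m_{r+1}\leq2p\,m_r\quad(r<p).
\end{equation}
Moreover, with $\gamma_r=\binom{p+k}{p-r}\big/\binom{p+k}k$, the sum
$\sum_r\gamma_rm_r$ is a convex combination of values $\db_\kappa(M)$ with
$\kappa_1\geq p$ and $\ell(\kappa)<\ell(\lambda)$.
\end{lemma}

\begin{proof}
Write $\lambda=(p,\mu)$ with $\mu\vdash q$.  Let $\Sn_q$ act on the first $q$
letters and $\Sn_p$ on the last $p$, and put $e=P_\mu P_{(p)}$.  Let $\Sigma_r$
be the sum of all products of $r$ disjoint transpositions, each exchanging one
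of the first $q$ letters with one of the last $p$.  It commutes with $e$.
Define
\[
 m_r=\frac{(p-r)!\,q!}{(f^\mu)^2}\,\EE\ip v{\Sigma_rev}.
\]

Put $J_i=\sum_{j<i}(j\,i)$ and $(z)_r=z(z+1)\cdots(z+r-1)$.  The product
$\prod_{i>q}(z+J_i)$ is the sum over the permutations in which $1,\dots,q$ lie in
distinct cycles, with weight $z$ for each further cycle.  Such a permutation is
uniquely $\tau\omega$, where $\tau$ is a term of some $\Sigma_r$, and
$\omega\in\Sn_p$ has the $r$ letters greater than $q$ that $\tau$ moves in
distinct cycles.  For fixed $\tau$ the weights sum to $(z+r)\cdots(z+p-1)$.  Hence
\[
 \prod_{i>q}(z+J_i)\,e=\sum_{r=0}^p\frac{(z)_p}{(z)_r}\,\Sigma_re .
\]
On $\mathcal S^\kappa$, the idempotent $e$ has rank $f^\mu$ if $\kappa/\mu$ is a
horizontal strip, and vanishes otherwise.  The product acts on its range by
$\prod_{b\in\kappa/\mu}(z+c(b))$.  Thus~\eqref{eq:average} gives
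\begin{equation}\label{eq:content}
 \sum_{r=0}^p\frac{p!\,m_r}{(p-r)!\,(z)_r}=\sum_\kappa w_\kappa(z)\db_\kappa(M),
 \qquad
 w_\kappa(z)=\frac{p!\,q!\,f^\kappa}{n!\,f^\mu\,(z)_p}\prod_{b\in\kappa/\mu}(z+c(b)),
\end{equation}
where $\kappa/\mu$ runs over horizontal strips of size $p$.  In particular
$\kappa_1\geq p$.  Taking $M=I$ shows that $\sum_\kappa w_\kappa(z)=1$.

At $z=-p$, the box $(1,p+1)$ annihilates every term with $\kappa_1>p$.  Only
$\kappa=\lambda$ remains, which proves the identity in~\eqref{eq:alternating}.
At $z=k+1$, the left side of~\eqref{eq:content} is $\sum_r\gamma_rm_r$.  All
weights are then nonnegative, and they vanish when $\kappa$ has $k+2$ rows.

It remains to prove the inequalities for $m_r$.  Fix an ordering and write
$ev=x\otimes y$.  The tensor $y$ is symmetric and lies in $W^{\otimes p}$, where
$W$ is the span of the last $p$ vectors and $d=\dim W\leq p$.  For
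$J\subseteq\{1,\dots,q\}$, let $c_J$ be obtained from $x\otimes\bar y$ by
contracting the factors of $x$ indexed by $J$ with $|J|$ factors of $\bar y$.
Each of the $p!/(p-r)!$ terms $\tau$ of $\Sigma_r$ that move a given set $J$ has
$\ip{x\otimes y}{\tau(x\otimes y)}=\norm{c_J}^2$.  Therefore
\[
 m_r=\frac{p!\,q!}{(f^\mu)^2}\,\EE\sum_{|J|=r}\norm{c_J}^2\geq0 .
\]
For $|J|=r<p$ we have
\[
 \sum_{j\notin J}\norm{c_{J\cup\{j\}}}^2=\ip{c_J}{\Theta c_J},\qquad
 \Theta=\sum_{a,b=1}^dE_{ab}\otimes e_{ab}.
\]
Here $E_{ab}$ is the action of a matrix unit of $\mathfrak{gl}(W)$ on
$\mathcal V^{\otimes(q-r)}$, and $e_{ab}$ is the corresponding matrix unit on one
factor $\overline W$.  Since $x$ has symmetry type $\mu$, the
$\mathfrak{gl}(W)$-types of $\mathcal V^{\otimes(q-r)}$ that occur in $c_J$ have
highest weights $\alpha\subseteq\mu$.  The tensor product of such a module with
$\overline W$ splits into modules whose highest weight is $\alpha$ with one
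entry $\alpha_i$ lowered by one.  Comparing the Casimir values
$\sum_i\alpha_i(\alpha_i+d+1-2i)$ shows that $\Theta$ acts on these by
$d+\alpha_i-i\leq2p$.  Summing over $J$ completes the proof.
\end{proof}

\begin{proposition}[Wide diagrams]\label{prop:wide}
If $\lambda_1\geq20(\ell(\lambda)-2)$, then $\db_\lambda(M)\leq\per M$ for every
$M\psd$.
\end{proposition}

\begin{proof}
Use induction on the number of rows, the case of one row being trivial.  The
partitions $\kappa$ in Lemma~\ref{lem:alternating} satisfy the hypothesis again,
so it suffices to show that $\sum_r(\gamma_r-(-1)^r)m_r\geq0$.  Since
$\gamma_r\geq1$ for $r\leq p-k$, a negative coefficient requires an even
$r>p-k$, and it is then at least $-1$.  There is nothing more to prove if $k=0$.
Otherwise put $r_0=p-2k$.  From $p\geq20k$ we get
\[
 \gamma_{r_0}=\prod_{j=k+1}^{2k}\frac{p+k+1-j}j\geq9^k,\qquad
 m_{r+1}\leq\tfrac{20}9m_r\leq\sqrt5\,m_r\quad(r\geq r_0).
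\]
The $m_r$ with even $r>p-k$ therefore sum to at most
$\frac54\,5^km_{r_0}\leq(\gamma_{r_0}-1)m_{r_0}$.
\end{proof}

\subsection{Cutting off long lines}

A \emph{line} of a diagram is a row or a column.

\begin{lemma}[Cutting inequality]\label{lem:cut}
Let $\pi$ consist either of the first $t$ rows of $\lambda$ or of its first
column, and let $\nu$ be the remaining diagram.  Put $\varepsilon=\sum2/\sqrt m$,
summed over the lengths $m$ of the removed lines.  For every $M\psd$,
\[
 \db_\lambda(M)\leq\EE_S\Bigl[\db_\pi(M_S)\,
 \db_\nu\bigl(M_{S^c}+(e^\varepsilon-1)B(M,S)\bigr)\Bigr],
\]
where $S$ is a uniformly random set of $|\pi|$ indices.
\end{lemma}

\begin{proof}
Put $p=|\pi|$ and $q=|\nu|$.  Let $\Pi_G$ project onto the vectors fixed by the
diagonal action of $G$ on $\mathcal S^\lambda\otimes\mathcal V^{\otimes n}$, and
abbreviate $\Pi=\Pi_{\Sn_n}$.  For any unit vector $u\in\mathcal S^\lambda$,
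Schur's lemma gives
\begin{equation}\label{eq:coefficient}
 \db_\lambda(M)=\EE\sum_\sigma\ip u{\sigma u}\ip v{\sigma v}
 =n!\,\EE\norm{\Pi(u\otimes v)}^2 .
\end{equation}
Let $\Sn_p$ act on the first $p$ letters.  The $\pi$-isotypic part of
$\mathcal S^\lambda$ is $\mathcal S^\pi\otimes\mathcal S^\nu$ as a module for
$\Sn_p\times\Sn_q$.  Take $u=u_1\otimes u_2$ in it, with unit factors.  Fix an
ordering, and put
\[
 x=\Pi_{\Sn_p}(u_1\otimes v_1\otimes\dots\otimes v_p),\qquad
 y=\Pi_{\Sn_q}(u_2\otimes v_{p+1}\otimes\dots\otimes v_n).
\]
Then $\Pi(u\otimes v)=\Pi(x\otimes y)$.

Let $W$ be the span of $v_1,\dots,v_p$.  Write $y=\sum_Jy_J$, where $y_J$ has its
factors indexed by $J$ in $W$ and the others in $W^\perp$, and put
$y_j=\sum_{|J|=j}y_J$.  The vectors $\Pi(x\otimes y_j)$ are mutually orthogonal.
Set $\xi=x\otimes y_{\{p+1,\dots,p+j\}}$.  Invariance of $y$ gives
\[
 \Pi(x\otimes y_j)=\binom qj\Pi\xi,\qquad
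 \binom qj\norm\xi^2=\norm x^2\norm{y_j}^2 .
\]
Only permutations in $\Sn_{p+j}\times\Sn_{q-j}$ contribute to $\ip\xi{\Pi\xi}$.
With $\Pi'=\Pi_{\Sn_{p+j}}$, it follows that
$\norm{\Pi\xi}^2\leq\binom n{p+j}^{-1}\norm{\Pi'\xi}^2$.

Let $Q$ be $P_\pi$ acting on the factor $\mathcal S^\lambda$ alone, and let
$\bar Q$ be the average of its $\Sn_{p+j}$-conjugates.  Then $Q\xi=\xi$ and
$\Pi'Q\Pi'=\bar Q\Pi'$, so $\norm{\Pi'\xi}^2\leq\norm{\bar Q}\norm\xi^2$.  The
nonzero eigenvalues of $\bar Q$ are $f^\pi f^\alpha/f^\kappa$.  Here
$\pi\subseteq\kappa\subseteq\lambda$, and $\kappa/\pi$ is a translate of a
partition $\alpha\vdash j$.  Combining these facts gives
\[
 n!\,\norm{\Pi(x\otimes y_j)}^2\leq
 p!\,q!\,\norm x^2\norm{y_j}^2\max_\kappa\frac{h_\kappa}{h_\pi h_\alpha}.
\]

The boxes of $\alpha$ have the same hooks in $\kappa$ as in $\alpha$.  Consider a
removed line of length $m$.  The hook of its $i$th box has length at least
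$m-i+1$ in $\pi$, and it grows by $\beta_i$ in $\kappa$, where $\beta$ is
$\alpha$ or its conjugate.  Since $\beta_i$ is nonincreasing, Chebyshev's sum
inequality bounds the contribution of this line to the hook ratio by
\[
 \exp\Bigl(\sum_{i=1}^m\frac{\beta_i}{m-i+1}\Bigr)
 \leq\exp\Bigl(\frac jm\sum_{i=1}^m\frac1i\Bigr)\leq e^{2j/\sqrt m}.
\]
Consequently
$n!\,\norm{\Pi(u\otimes v)}^2\leq p!\,\norm x^2\cdot q!\sum_je^{\varepsilon j}\norm{y_j}^2$.
The last sum is what $\norm y^2$ becomes when the $W$-components of
$v_{p+1},\dots,v_n$ are multiplied by $e^{\varepsilon/2}$.  The new vectors have
Gram matrix $M_{S^c}+(e^\varepsilon-1)B(M,S)$, where $S$ labels the first $p$
vectors.  Average first over the orderings within $S$ and $S^c$,
using~\eqref{eq:coefficient} for $\pi$ and $\nu$, and then over $S$.
\end{proof}

\section{Class functions with geometric decay}\label{sec:analytic}

\subsection{Permanents of random submatrices}

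Choose unit Gram vectors $v_i\in\CC^n$ for $A$.  Let $z$ be a standard complex
Gaussian vector in $\CC^n$, and put $\zeta_i=v_i^*z$.  Wick's formula gives
$\per A_S=\EE\prod_{i\in S}|\zeta_i|^2$.  For $0\leq\theta\leq1$ define
\begin{equation}\label{eq:Z}
 Z(\theta)=\sum_S\theta^{|S|}(1-\theta)^{n-|S|}\per A_S=\EE\prod_iw_i,
 \qquad w_i=1-\theta+\theta|\zeta_i|^2 .
\end{equation}
In particular $Z(1)=\per A$.

\begin{lemma}[Growth of $Z$]\label{lem:growth}
For every $\theta\in(0,1)$ there is an index set $U$ such that
\[
 \norm{A_{U^c}}\leq\frac{24}{\theta(1-\theta)},\qquad
 \frac{Z'(\theta)}{Z(\theta)}\geq\frac{\theta(1-\theta)}{192}
 \bigl(|U|+\norm{X_{U^c}}_F^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $Q$ be the probability measure with density $Z^{-1}\prod_iw_i$ with respect
to the Gaussian measure, and let
\[
 U=\{i:Q(|\zeta_i|^2>4)>\tfrac13\}.
\]
With $W_i=\prod_{j\neq i}w_j$, we have $Z'/Z=\sum_ig_i$, where
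$g_i=Z^{-1}\EE[(|\zeta_i|^2-1)W_i]$.

The function $W_i$ is a sum of squared moduli of holomorphic polynomials.  Hence
the conditional mean of $W_i/Z$ given $|\zeta_i|^2=t$ is $\sum_kb_kt^k/k!$ with
all $b_k\geq0$.  Since $t$ has density $e^{-t}$, we get
$\sum_kb_k(1+\theta k)=1$ and $g_i=\sum_kkb_k$.  Therefore
\[
 Q(|\zeta_i|^2>4)\leq b_0\int_4^\infty te^{-t}\,dt+\sum_{k\geq1}(1+k)b_k
 \leq5e^{-4}+2g_i .
\]
Thus $g_i\geq\frac19$ for $i\in U$.

Let $\partial$ be the complex derivative in the direction of a unit vector $e$.
A smooth positive function $f$ satisfies
$\partial\bar\partial f\geq f\,\partial\bar\partial\log f$, and
\[
 \partial\bar\partial\log w_j=\theta(1-\theta)|v_j^*e|^2w_j^{-2}.
\]
Take $e=v_i$ and integrate by parts to obtain
\[
 g_i=Z^{-1}\EE[\partial\bar\partial W_i]
 \geq\theta(1-\theta)\sum_{j\neq i}|A_{ij}|^2\,\EE_Q[w_i^{-1}w_j^{-2}].
\]
For $i,j\notin U$, both $w_i$ and $w_j$ are at most $4$ with $Q$-probability at
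least $\frac13$.  The last expectation is then at least $1/192$.  Summing over
$i$ proves the bound for $Z'/Z$.

Finally take any unit vector $e$, and let $f=e^{-\norm z^2}\prod_jw_j$.  The
Lebesgue integral of $\partial\bar\partial f$ vanishes, so
\[
 \theta(1-\theta)\sum_j|v_j^*e|^2\,\EE_Q[w_j^{-2}]\leq1 .
\]
For $j\notin U$ we have $\EE_Q[w_j^{-2}]\geq\frac1{24}$, which gives the norm
bound.
\end{proof}

Let $\mathsf p_s(A)$ be the mean of $\per A_S$ over the sets $S$ of size $s$.
By~\eqref{eq:lieb}, it is at least one and is nondecreasing in $s$.

\begin{corollary}[Gain from deleting indices]\label{cor:gain}
For every $\eta\in(0,1)$ there is $c>0$ such that, for all sufficiently large
$n$, all $n\times n$ correlation matrices $A$, and all $s\leq(1-\eta)n$,
\[
 \mathsf p_s(A)\leq e^{-c\Delta(A)}\per A .
\]
\end{corollary}

\begin{proof}
Put $\theta=1-\eta/2$.  Integrating Lemma~\ref{lem:growth} over $[\theta,1]$ and
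using Lemma~\ref{lem:delta}(iii) gives $Z(\theta)\leq e^{-2c\Delta(A)}\per A$,
with $c>0$ depending only on $\eta$.  By Hoeffding's inequality, the sets with
$|S|<s$ have total weight at most $\beta=e^{-\eta^2n/2}$ in~\eqref{eq:Z}.  Hence
\[
 Z(\theta)\geq(1-\beta)\mathsf p_s+\beta\geq\mathsf p_s^{1-\beta}.
\]
It remains to check that $\beta\log\mathsf p_s\leq c\Delta(A)$.  If
$n\norm X_F\leq\frac12$, then
$\per A\leq1+\sum_{j\geq2}(n\norm X_F)^j\leq1+2n^2\norm X_F^2$.  Otherwise
$\log\per A\leq n\log n\leq4n^4\norm X_F^2$.  In both cases
Lemma~\ref{lem:delta}(iv) gives $\log\mathsf p_s\leq16n^5\Delta(A)$, which
suffices for large $n$.
\end{proof}

\subsection{An upper bound by elimination}

\begin{lemma}[Elimination bound]\label{lem:elimination}
Let $M$ be an $N\times N$ Hermitian matrix with diagonal entries in $[0,1]$ and
off-diagonal part $Y$.  Suppose that $\rho>0$ and $\rho\norm Y\leq\frac1{16}$.
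If $\phi$ is a class function on $\Sn_N$ with $\phi(1)=1$ and
$|\phi(\sigma)|\leq(\rho/4)^{s(\sigma)}$, then
\[
 |d_\phi(M)|\leq\exp\bigl(8\rho^2\norm Y_F^2\bigr).
\]
\end{lemma}

\begin{proof}
For $p=(p_2,\dots,p_N)$ with $|p_l|=\rho^l$, let $p^\sigma$ be the product of
$p_l$ over the nontrivial cycles of $\sigma$, where $l$ is the length.  Distinct
classes give distinct monomials.  At most $2^{s-1}$ classes move $s$ points, so
the function
\[
 1+2\Rea\sum_{[\sigma]\neq[1]}\phi(\sigma)\rho^{-2s(\sigma)}\overline{p^\sigma}
\]
is a probability density on the torus of all such $p$.  The mean of $p^\sigma$
under this density is $\phi(\sigma)$.  It therefore suffices to prove the bound
with $p^\sigma$ in place of $\phi(\sigma)$.

Define a linear functional $\tau$ on $\CC[u]$ by $\tau(u^l)=p_l(2\rho)^{-l}$ for
$2\leq l\leq N$, and by zero on all other monomials.  Cauchy's estimates give
$|\tau(f)|\leq\frac12\max_{|u|=1}|f(u)|$.  Let $K$ be a matrix over $\CC[u]$
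indexed by a subset of $\{1,\dots,N\}$.  Give a fixed point $i$ the weight
$M_{ii}+\tau(K_{ii})$, and give a longer cycle $(i_1\dots i_l)$ the weight
$\tau(K_{i_1i_2}\cdots K_{i_li_1})$.  Let $\Phi(K)$ be the sum, over all
permutations of the index set, of the product of the cycle weights.  The
quantity to be bounded is $\Phi(K^{(1)})$, where $K^{(1)}=2\rho uY$.

Suppose that $K^{(j)}$ is indexed by $j,\dots,N$, and write
\[
 K^{(j)}=\begin{pmatrix}k_j&r\\c&K'\end{pmatrix},\qquad g(t)=\Phi(K'+t\,cr).
\]
The index $j$ is either fixed or inserted into a cycle on the other indices.
Hence $\Phi(K^{(j)})=(M_{jj}+\tau(k_j))g(0)+g'(0)$.  For $|\omega|=1$,
\[
 g(0)+\omega g'(0)=\frac1{2\pi}\int_0^{2\pi}g(2\omega e^{i\varphi})(1+\cos\varphi)\,d\varphi,
\]
so $|g(0)|+|g'(0)|\leq|g(t_j)|$ for some $t_j$ with $|t_j|=2$.  Put
$K^{(j+1)}=K'+t_jcr$.  Iteration gives
\begin{equation}\label{eq:pivots}
 |\Phi(K^{(1)})|\leq\prod_{j=1}^N\bigl(1+|\tau(k_j)|\bigr).
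\end{equation}

Fix $u$ with $|u|=1$, so that $\norm{K^{(1)}}\leq\frac18$.  We claim that
\begin{equation}\label{eq:pivot-bound}
 |k_j|\leq16\rho^2\sum_i|Y_{ij}|^2\leq\tfrac1{16}.
\end{equation}
Assume this for all $i<j$.  Then $\delta_i=-1/t_i-k_i$ has modulus at least
$\frac38$.  Gaussian elimination of the first $j-1$ indices of
$K^{(1)}+\diag(\delta_1,\dots,\delta_{j-1},0,\dots,0)$ has pivots $-1/t_i$ and
leaves the Schur complement $K^{(j)}$.  The eliminated block has an inverse of
norm at most $(\frac38-\frac18)^{-1}=4$.  Since $K^{(1)}_{jj}=0$, the Schur
complement formula proves~\eqref{eq:pivot-bound}.  Substitution
in~\eqref{eq:pivots} finishes the proof.
\end{proof}

\subsection{Dominance with a margin}

The next result permits a positive-semidefinite perturbation $E$, as required
by Lemma~\ref{lem:cut}.

\begin{proposition}[Decaying class functions]\label{prop:decay}
There are absolute constants $\rho_0\in(0,1)$ and $c_0>0$ with the following
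property.  Let $\phi$ be a class function on $\Sn_N$ with $\phi(1)=1$ and
$|\phi(\sigma)|\leq\rho_0^{s(\sigma)}$.  If $A$ is an $N\times N$ correlation
matrix and $0\preceq E\preceq A$, then
\[
 |d_\phi(A+E)|\leq e^{2\tr E-c_0\Delta(A)}\per A .
\]
\end{proposition}

\begin{proof}
Among the sets $U$ with $\norm{A_{U^c}}\leq128$, choose one that minimizes
$\Psi=|U|+\norm{X_{U^c}}_F^2$.  Lemma~\ref{lem:growth} shows that $Z$ is
nondecreasing, and integration over $[\frac14,\frac12]$ gives
\begin{equation}\label{eq:margin}
 \log Z(\tfrac14)\leq\log\per A-2^{-12}\Psi .
\end{equation}

We first construct a diagonal scaling.  Put $\beta=2^{-16}$, and choose
$\Gamma\psd$ to maximize $\sum_i\log(1+\beta^2v_i^*\Gamma v_i)-\tr\Gamma$.  Write
$s_i=v_i^*\Gamma v_i$, $D_i=1+\beta^2s_i$, $D=\diag(D_i)$, and $t=\tr\Gamma$.
The first-order conditions are
\[
 \beta^2\sum_i\frac{v_iv_i^*}{D_i}\preceq I,\qquad t=\sum_i\frac{\beta^2s_i}{D_i}.
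\]
In particular $\norm{D^{-1/2}AD^{-1/2}}\leq\beta^{-2}$.  Let
$V=\{i:s_i\geq1/\beta\}$ and $b=\beta^2\sum_{i\notin V}s_i$.  Then $t\leq|V|+b$.
Also $\sum_{i\notin U}s_i\leq128t$, so $b\leq\beta|U|+t/2$.  Hence
\[
 b\leq2\beta|U|+|V|,\qquad t\leq2\beta|U|+2|V| .
\]

Consider the complex Gaussian measure with covariance $I+\Gamma$.  Its relative
entropy with respect to the standard measure is
$\tr\Gamma-\log\det(I+\Gamma)\leq t$.  Under it, $\log|\zeta_i|^2$ has mean
$\log(1+s_i)-\gamma$, where $\gamma<1$ is Euler's constant.  Changing measure in
Wick's formula and applying Jensen's inequality gives
\[
 \log\per A_V\geq\sum_{i\in V}\log s_i-|V|-t .
\]
By~\eqref{eq:lieb} and~\eqref{eq:Z}, $Z(\frac14)\geq4^{-|V|}\per A_V$.  Since
$D_i\leq2\beta s_i$ on $V$, we conclude that
\begin{align}
 \log\det D&\leq\sum_{i\in V}\log s_i+|V|\log(2\beta)+b\nonumber\\
 &\leq\log Z(\tfrac14)+|V|\bigl(\log(8\beta)+4\bigr)+4\beta|U|
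 \leq\log Z(\tfrac14)+2^{-14}\Psi .\label{eq:detD}
\end{align}

Now put $\tilde D=\diag(D_i(1+E_{ii}))$ and
$M=\tilde D^{-1/2}(A+E)\tilde D^{-1/2}$.  The diagonal of $M$ lies in $[0,1]$,
and its off-diagonal part $Y$ satisfies $\norm Y\leq2\beta^{-2}$.  Both
$D^{-1/2}XD^{-1/2}$ and $D^{-1/2}ED^{-1/2}$ have norm at most $\beta^{-2}$.
Estimating separately the rows and columns indexed by $U$ gives
\[
 \norm Y_F^2\leq2\bigl(\norm{X_{U^c}}_F^2+2\beta^{-4}|U|\bigr)+2\beta^{-2}\tr E
 \leq4\beta^{-4}(\Psi+\tr E).
\]
Define $\rho$ by $32\rho^2\beta^{-4}=2^{-14}$, and put $\rho_0=\rho/4$.  Then
$\rho\norm Y\leq\frac1{16}$.  Since $d_\phi(A+E)=d_\phi(M)\det\tilde D$,
Lemma~\ref{lem:elimination} gives
\[
 \log|d_\phi(A+E)|\leq\log\det D+\tr E+2^{-14}(\Psi+\tr E).
\]
By~\eqref{eq:margin} and~\eqref{eq:detD}, this is at most
$\log\per A+2\tr E-2^{-13}\Psi$.  Finally, $\Psi\geq\Delta(A)/2$ by
Lemma~\ref{lem:delta}(iii).
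\end{proof}

To apply the proposition we quote two character bounds.  Let $|\sigma|$ be the
least number of transpositions with product $\sigma$, so that
$s(\sigma)/2\leq|\sigma|\leq s(\sigma)$.  F\'eray and \'Sniady \cite{fs} proved
that, for an absolute constant $a$ and all $\lambda\vdash N$,
\begin{equation}\label{eq:fs}
 \frac{|\chi_\lambda(\sigma)|}{f^\lambda}
 \leq\Bigl(\frac aN\max\{\lambda_1,\ell(\lambda),|\sigma|\}\Bigr)^{|\sigma|}.
\end{equation}
Larsen and Shalev \cite{ls} proved that
\begin{equation}\label{eq:ls}
 |\chi_\mu(\sigma)|\leq(f^\mu)^{1/2+o(1)}\qquad(s\to\infty),
\end{equation}
uniformly over $\mu\vdash s$ and fixed-point-free $\sigma\in\Sn_s$.

\begin{lemma}[Balanced diagrams]\label{lem:balanced}
There is $\varepsilon_0\in(0,1)$ such that
$|\chi_\lambda(\sigma)|\leq\rho_0^{s(\sigma)}f^\lambda$ whenever
$\lambda\vdash N$ and $\max\{\lambda_1,\ell(\lambda)\}\leq\varepsilon_0N$.
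\end{lemma}

\begin{proof}
Choose $\beta\in(0,1)$ with $a\beta\leq\rho_0^2$, and let
$\varepsilon_0\leq\beta$.  If $s=s(\sigma)\leq\beta N$, apply~\eqref{eq:fs}.
Otherwise restrict to the symmetric group on the moved points.  Then
$\chi_\lambda(\sigma)/f^\lambda$ is a convex combination of values
$\chi_\mu(\sigma)/f^\mu$ with $\mu\subseteq\lambda$ and $\mu\vdash s$.  The hooks
of $\mu$ have length at most $2\varepsilon_0s/\beta$, so
$f^\mu\geq(\beta/(2e\varepsilon_0))^s$.  Also $s>\beta/\varepsilon_0$, because
$\varepsilon_0N\geq1$.  For sufficiently small $\varepsilon_0$,
inequality~\eqref{eq:ls} therefore gives
$|\chi_\mu(\sigma)|/f^\mu\leq(f^\mu)^{-1/3}\leq\rho_0^s$.
\end{proof}

We call a diagram \emph{balanced} if it satisfies the hypothesis of this lemma.

\section{Primitive groups of large degree}\label{sec:large}

Throughout this section $\Delta=\Delta(A)$.

\subsection{The symmetric group}

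\begin{proposition}[Diagrams that are not wide]\label{prop:narrow}
There is an absolute constant $c_1>0$ such that, for all sufficiently large $n$,
every $\lambda\vdash n$ with $\lambda_1\leq20\,\ell(\lambda)$, and every
$n\times n$ correlation matrix $A$,
\[
 \db_\lambda(A)\leq e^{-c_1\Delta}\per A .
\]
\end{proposition}

\begin{proof}
If $\lambda$ is balanced, apply Proposition~\ref{prop:decay} with $E=0$.
Otherwise $\ell(\lambda)\geq2\eta n$, where $\eta=\varepsilon_0/40$.  Let $c$ be
the constant of Corollary~\ref{cor:gain} for this $\eta$, and put
$\delta=\min\{c/20,10^{-3}\}$.  Let $N_0$ be sufficiently large in terms of $\eta$
and $\delta$, and then let $n$ be sufficiently large in terms of $N_0$.

We begin by choosing the cuts.  Delete the first column of $\lambda$.  While the
remaining diagram has more than $N_0$ boxes and is not balanced, delete the
longer of its first row and its first column.  The final diagram $\nu$ is
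balanced or has at most $N_0$ boxes.

Let $N_j>N_0$ be the size just before the $j$th deletion.  That deletion removes
at least $2\eta N_j$ boxes.  The $N_j$ thus decrease geometrically, and the
number of deletions from the $j$th onward is at most
\[
 1+\frac{\log N_j}{2\eta}\leq\frac{\eta N_j}{20}.
\]
Suppose that $t$ rows are deleted in all, and put
$\pi=(\lambda_1,\dots,\lambda_t)$.  If $t\geq1$, the bound at the first row
deletion gives $\pi_1\geq20t$.  Hence Proposition~\ref{prop:wide} applies to $\pi$.

Now perform the same deletions in a different order: first all $t$ rows, then
the columns from left to right.  The rows can only become longer.  A column
loses at most one box for each row that was originally deleted after it.  The
line from step $j$ therefore still has at least $\eta N_j$ boxes.  For large
$N_0$, the sum of $2/\sqrt m$ over all the resulting lengths $m$ is at most
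$\delta$.

Apply Lemma~\ref{lem:cut} once to $\pi$, if $t\geq1$, and then once to each
column.  This produces a uniformly random partition of the indices into a set
$S$ for $\pi$, sets $C_1,C_2,\dots$ for the columns, and a set $R$ for $\nu$.
Here $|C_1|\geq\eta n$.  At each stage the current matrix has the form $A_J+E$,
where $J$ is the set of remaining indices and $E\psd$.  By
Lemma~\ref{lem:delta}(ii), $A_J+E\preceq e^\delta A_J$ throughout.

Let $\vartheta$ be the total trace added so far.  By Lemma~\ref{lem:delta}(i),
the current matrix has $\Delta(A_J+E)\leq\Delta+\vartheta$.  By
Lemma~\ref{lem:delta}(ii), a cut with parameter $\varepsilon$ multiplies
$\Delta+\vartheta$ by at most $1+2(e^\varepsilon-1)\leq e^{2\varepsilon}$.
Therefore $\vartheta\leq(e^{2\delta}-1)\Delta\leq3\delta\Delta$ at the end.  Each
column contributes a determinant, and Hadamard's inequality bounds the product
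of these determinants by $e^\vartheta$.  We obtain
\begin{equation}\label{eq:after-cuts}
 \db_\lambda(A)\leq e^{3\delta\Delta}\,
 \EE\bigl[\per A_S\;\db_\nu(A_R+E)\bigr],
\end{equation}
where the random matrix $E$ satisfies $0\preceq E\preceq2\delta A_R$ and
$\tr E\leq3\delta\Delta$.

If $\nu$ is balanced, Proposition~\ref{prop:decay} gives
$\db_\nu(A_R+E)\leq e^{6\delta\Delta}\per A_R$.  By~\eqref{eq:lieb}, the right
side of~\eqref{eq:after-cuts} is then at most
$e^{9\delta\Delta}\,\mathsf p_{|S|+|R|}(A)$.

Suppose instead that $|\nu|\leq N_0$.  We claim that
\begin{equation}\label{eq:small-core}
 \db_\nu(A_R+E)\leq e^{2\tr E}\bigl(1+10^6N_0!\,\norm{X_R}_F^2\bigr).
\end{equation}
Rescale $A_R+E$ to unit diagonal, at the cost of a factor at most $e^{\tr E}$.
If $\norm{X_R}_F\geq10^{-3}$, the trivial bound $N_0!$
proves~\eqref{eq:small-core}.  Otherwise $\norm E\leq1/256$, and the rescaled
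off-diagonal part $Y$ satisfies
\[
 \norm Y\leq\tfrac1{64},\qquad
 \norm Y_F^2\leq2\norm{X_R}_F^2+\tfrac1{128}\tr E .
\]
Lemma~\ref{lem:elimination} with $\rho=4$ then proves~\eqref{eq:small-core}.
Given $S$, the set $R$ is uniformly distributed in $S^c$, and
$|S^c|\geq\eta n$.  Hence Lemma~\ref{lem:delta}(iv) gives
\[
 \EE\bigl[\norm{X_R}_F^2\bigm|S\bigr]\leq\Bigl(\frac{N_0}{\eta n}\Bigr)^2\norm X_F^2
 \leq\frac{4N_0^2}{\eta^2n}\,\Delta .
\]
For large $n$, the right side of~\eqref{eq:after-cuts} is at most
$e^{10\delta\Delta}\,\mathsf p_{|S|}(A)$.

In both cases $|S|+|R|\leq(1-\eta)n$.  Corollary~\ref{cor:gain} now gives
\[
 \db_\lambda(A)\leq e^{(10\delta-c)\Delta}\per A\leq e^{-c\Delta/2}\per A .\qedhere
\]
\end{proof}

Propositions~\ref{prop:wide} and~\ref{prop:narrow} together cover every
partition of a sufficiently large $n$.

\subsection{The alternating group}

\begin{proposition}[Alternating groups]\label{prop:alternating}
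Inequality~\eqref{eq:main} holds for $H=\An_n$ when $n$ is sufficiently large.
\end{proposition}

\begin{proof}
If $\chi$ is the restriction of $\chi_\lambda$, its normalized function is the
average of the normalized immanants of $\lambda$ and its conjugate.  Otherwise
$\chi$ is one of the two constituents of $\chi_\lambda$ for a self-conjugate
$\lambda$.  Let $\phi_+,\phi_-$ be these constituents, normalized and extended by
zero to $\Sn_n$.  They are positive-definite functions, and
$\phi_++\phi_-=2\chi_\lambda/f^\lambda$.  Proposition~\ref{prop:narrow} gives
\begin{equation}\label{eq:split}
 d_{\phi_+}(A)+d_{\phi_-}(A)\leq2e^{-c_1\Delta}\per A .
\end{equation}
Both terms are nonnegative, so we may assume that $c_1\Delta\leq\log2$.  By
Lemma~\ref{lem:delta}(iv), $\norm X_F$ is then bounded by an absolute constant.

The functions $\phi_\pm$ differ only on one cycle type, which has distinct odd
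parts \cite{jk}.  This type moves $N\in\{n-1,n\}$ points.  Restricting $\phi_\pm$
to the permutations of $J$, we therefore have
\[
 d_{\phi_+}(A)-d_{\phi_-}(A)=\sum_{|J|=N}\bigl(d_{\phi_+}(X_J)-d_{\phi_-}(X_J)\bigr).
\]
For a positive-definite function $\phi$ on $\Sn_N$, we can write
$d_\phi(Y)=\tr(\Omega Y^{\otimes N})$ with $\Omega\psd$.  Thus
$|d_\phi(Y)|\leq d_\phi(|Y|)$ for Hermitian $Y$, where $|Y|=(Y^2)^{1/2}$.  The
$J$th summand consequently has modulus at most $2\max_\mu\db_\mu(|X_J|)$, the
maximum being over $\mu\subseteq\lambda$ with $\mu\vdash N$.

The decreasing eigenvalues $y_i$ of $|X_J|$ satisfy $y_i\leq\norm X_F/\sqrt i$.
The operator $P_\mu|X_J|^{\otimes N}\psd$ has trace $f^\mu s_\mu(y)$, where
$s_\mu$ is the Schur function.  Its $N!$ diagonal entries with distinct indices
sum to $(f^\mu)^2\db_\mu(|X_J|)$.  The hook-content formula now gives
\[
 \db_\mu(|X_J|)\leq\frac{s_\mu(1^N)}{f^\mu}\prod_iy_i^{\mu_i}
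 \leq\bigl(2e\norm X_F\bigr)^N\prod_ii^{-\mu_i/2}.
\]
At least $n/2$ boxes of $\lambda$ lie on or below the diagonal.  At most $n/4$ of
them lie in rows $i\leq\sqrt n/2$.  For large $n$, the last product is therefore
at most $(\sqrt n/2)^{-n/10}$.  Since $\norm X_F$ is bounded and
$\norm X_F^2\leq4n\Delta$, it follows that
\[
 |d_{\phi_+}(A)-d_{\phi_-}(A)|\leq c_1\Delta
\]
for large $n$.  Finally, $1-e^{-c_1\Delta}\geq c_1\Delta/2$ and $\per A\geq1$,
so~\eqref{eq:split} yields $d_{\phi_\pm}(A)\leq\per A$.
\end{proof}

\subsection{The remaining primitive groups}

Let $H\leq\Sn_n$ be primitive with $\An_n\not\leq H$.  We quote two results; they
are the only inputs that depend on the classification of finite simple groups.
Mar\'oti \cite{maroti} proved that $|H|<50n^{\sqrt n}$.  Liebeck and Saxl
\cite{liebecksaxl} proved that every nonidentity element of $H$ moves at least
$n/3$ points, unless $H\leq\Sn_m\wr\Sn_r$ acts on the $n=\binom mk^r$ ordered
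$r$-tuples of $k$-subsets of an $m$-set.  In the exceptional case $m\geq5$,
$1\leq k\leq m/2$, and $(k,r)\neq(1,1)$.

\begin{proposition}[Other primitive groups]\label{prop:primitive}
If $n$ is sufficiently large and $H\leq\Sn_n$ is primitive with
$\An_n\not\leq H$, then $\sum_{\sigma\in H}|a_\sigma|\leq\per A$.
\end{proposition}

\begin{proof}
A cycle of length $l\geq2$ contains a matching with $\lfloor l/2\rfloor\geq l/3$
edges.  The geometric mean of $\prod x_e$ over the rotations of this matching is
at least the modulus of the cycle's monomial.  Hence every $\sigma\neq1$ has a
matching $\mathcal M$ with $|\mathcal M|\geq s(\sigma)/3$ and
$\prod_{e\in\mathcal M}x_e\geq|a_\sigma|$.  By~\eqref{eq:lieb},
\[
 \per A\geq\prod_{e\in\mathcal M}(1+x_e)\geq1+(2^{s(\sigma)/3}-1)|a_\sigma| .
\]
It suffices to show that $\sum_{\sigma\in H\setminus\{1\}}(2^{s(\sigma)/3}-1)^{-1}\leq1$.
The elements with $s(\sigma)\geq n/3$ contribute $o(1)$ by Mar\'oti's bound.

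Other elements occur only in the exceptional case, where $m\leq2\sqrt n$.  An
element that permutes the $r$ coordinates nontrivially fixes at most
$n/\binom mk\leq n/5$ points, so it has already been counted.  Consider
$\sigma=(\sigma_1,\dots,\sigma_r)\in\Sn_m^r$ with $\max_is(\sigma_i)=j\geq2$.
There are at most $m^{jr}\leq n^j$ such elements.  If $s(\sigma_i)=j$ and $K$ is
a random $k$-subset, then $|\sigma_i(K)\setminus K|$ is at most $k$ and has mean
\[
 \frac{jk(m-k)}{m(m-1)}\geq\frac{jk}{2m}.
\]
Thus $s(\sigma)\geq jn/(2m)\geq j\sqrt n/4$.  These elements contribute at most
$\sum_{j\geq2}2n^j2^{-j\sqrt n/12}=o(1)$.
\end{proof}

\subsection{Completion of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:reductions}, it is enough to consider correlation matrices.
Part (a) is Proposition~\ref{prop:five} together with the known orders
$n\leq4$.  Part (c) is Proposition~\ref{prop:wide}.  In part (b),
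Propositions~\ref{prop:wide} and~\ref{prop:narrow} treat $\Sn_n$, and
Proposition~\ref{prop:alternating} treats $\An_n$.  Since
$|\chi(\sigma)|\leq\chi(1)$, Proposition~\ref{prop:primitive} treats all other
primitive groups.
\end{proof}

\section{A low-rank consequence}\label{sec:rank}

Part (c) of Theorem~\ref{thm:main} replaces $n_0$ by an explicit threshold when
the rank is bounded.

\begin{corollary}[Immanants of low-rank matrices]
Let $M\psd$ have order $n$ and rank $r\geq1$.  If $n\geq20r(r-2)$, then
$\db_\lambda(M)\leq\per M$ for every $\lambda\vdash n$.
\end{corollary}

\begin{proof}
The Gram vectors lie in an $r$-dimensional space, so $\db_\lambda(M)=0$ when
$\ell(\lambda)>r$.  Otherwise $\lambda_1\geq n/r\geq20(\ell(\lambda)-2)$, and
Proposition~\ref{prop:wide} applies.
\end{proof}

\end{document}
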